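\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Om{\Omega}
\def\lb{\lambda}
\def\eps{\varepsilon}
\def\LL{\mathcal{L}}
\def\QQ{\mathcal{Q}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\title{P\'olya's Conjecture for the Third Eigenvalue\\ of Arbitrary Planar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the third eigenvalue of the Dirichlet Laplacian satisfies
$$\lb_3(\Om)\,|\Om|\ge12.01\,\pi$$
for every open set $\Om\subset\R^2$ of finite area, with no assumption on its topology or regularity. This settles P\'olya's conjecture for $k=3$, the first index not covered by the inequalities of Faber--Krahn and Krahn--Szeg\H o. The proof reduces the problem to Hill's equation by means of the phase of a complex eigenfunction.
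\end{abstract}

\section{Introduction}\label{sintro}

A basic problem of spectral optimization is to determine the quantities
\be\label{minpb}
\lb_k^*=\inf\big\{\lb_k(\Om)\,|\Om|\ :\ \Om\subset\R^2\mbox{ open},\ 0<|\Om|<\infty\big\},
\ee
where $\lb_k(\Om)$ is the $k$-th eigenvalue of the Dirichlet Laplacian and $|\Om|$ is the area. We refer to the books \cite{hen06,hepi18} for an account of the subject. Weyl's law gives $\lb_k(\Om)|\Om|\sim4\pi k$ for each fixed set, and P\'olya \cite{pol54,pol61} conjectured that
\be\label{polya}
\lb_k(\Om)\,|\Om|\ge4\pi k\qquad\mbox{for every }\Om\mbox{ and every }k\ge1.
\ee
The known results are of three kinds.

\medskip{\it Special domains.} Inequality \eqref{polya} was proved by P\'olya \cite{pol61} for tiling domains, and by Filonov, Levitin, Polterovich and Sher for disks \cite{flps23} and annuli \cite{flps26}. Recently Tang and Wang \cite{tw26} proved it for simply connected planar domains; see also the exact Weyl formula of Baur \cite{baur26} for rectifiable Jordan domains. These results do not cover general domains with holes. Joining the holes by slits is of no help, because it increases the eigenvalues.

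\medskip{\it Smaller constants.} For arbitrary sets, the inequalities of Berezin \cite{ber72} and Li--Yau \cite{ly83} give \eqref{polya} with an extra factor $1/2$ on the right-hand side. Speciel \cite{spe26} has raised this factor to $2/3$.

\medskip{\it Low eigenvalues.} Let $j_{m,l}$ be the $l$-th positive zero of the Bessel function $J_m$. The inequalities of Faber--Krahn and Krahn--Szeg\H o state that
$$\lb_1^*=\pi j_{0,1}^2=5.783\ldots\,\pi,\qquad\lb_2^*=2\pi j_{0,1}^2=11.566\ldots\,\pi,$$
so \eqref{polya} holds for $k=1,2$. In higher dimensions the same inequalities cover more indices (see \cite{fre19}). In the plane they just miss the value $12\pi$ required for $k=3$.

\medskip The infimum $\lb_3^*$ is attained among quasi-open sets, by a theorem of Bucur and Henrot \cite{buhe00}. Wolf and Keller \cite{woke94} conjectured that the disk is optimal, which would give $\lb_3^*=\pi j_{1,1}^2=14.68\ldots\,\pi$. To our knowledge, the best explicit lower bound for arbitrary sets has remained the one inherited from $\lb_2^*$.

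In this paper we prove (Theorem \ref{main}) that
\be\label{result}
\lb_3^*\ge12.01\,\pi.
\ee
Hence P\'olya's conjecture holds for the third eigenvalue of every planar open set, whatever the number of its holes. We do not prove \eqref{polya} for $k\ge4$, nor the optimality of the disk.

The difficulty is that a third eigenfunction may have only two nodal domains. We first cut the domain along a part of the nodal set, so as to obtain $\lb_2=\lb_3$. We then have a complex eigenfunction $U=\rho e^{i\varphi}$, and the energy of the functions $\rho\,h(\varphi)$ can be computed exactly. It is the quadratic form of a Hill equation whose second gap is closed. For such equations we prove an alternative: either there are three functions with disjoint supports and low energy, or the heat trace is large. In the first case \eqref{result} follows from the Faber--Krahn inequality, and in the second from Luttinger's inequality for the heat trace.

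The deformation along the nodal set is in the spirit of the spectral flow used by Berkolaiko, Cox and Marzuola \cite{bcm19} to study the nodal deficiency. Test functions built from the direction of a vector of eigenfunctions were used by Lee, Oveis Gharan and Trevisan \cite{lot14} for higher order Cheeger inequalities on graphs. The analysis of Hill's equation relies on the quasi-momentum of Marchenko and Ostrovskii \cite{maos75}.

\section{Notations and preliminaries}\label{sprel}

We collect in this section the classical results on which the proof rests. We denote by $B$ the unit disk and by $\T$ the circle $\R/2\pi\mathbb Z$. Eigenvalues are repeated according to multiplicity.

For an open set $\Om\subset\R^2$, we identify $H^1_0(\Om)$ with the space of functions in $H^1(\R^2)$ whose quasi-continuous representative vanishes quasi-everywhere outside $\Om$ (see \cite{hepi18}). Countable sets have zero capacity in the plane. We use the Faber--Krahn inequality in the form
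\be\label{fk}
|\{f\ne0\}|\int_{\R^2}|\nabla f|^2\,dx\ge\pi j_{0,1}^2\int_{\R^2}f^2\,dx,
\ee
valid for $f\in H^1(\R^2)$ with $|\{f\ne0\}|<\infty$.

The {\it heat trace} of a bounded open set is
$$Z_\Om(t)=\sum_{j\ge1}e^{-t\lb_j(\Om)}.$$
Comparison with the heat kernel of the plane gives $Z_\Om(t)\le|\Om|/(4\pi t)$. The following theorem is due to Luttinger \cite{lut73}; it is a consequence of the rearrangement inequality of \cite{bll74}.

\begin{teo}\label{lutt}
If $\Om\subset\R^2$ is a bounded open set with $|\Om|\le\pi$, then $Z_\Om(t)\le Z_B(t)$ for every $t>0$.
\end{teo}

We shall need one value of the right-hand side.

\begin{lemma}\label{disk}
We have $Z_B(0.13)<0.8673$.
\end{lemma}

\begin{proof}
The eigenvalues of $B$ are the numbers $j_{m,l}^2$, simple for $m=0$ and double for $m\ge1$. By \cite[Table 9.5]{abst}, exactly seventeen of them are smaller than $95$. They are listed below, together with upper bounds for their contribution to $Z_B(0.13)$.
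$$\begin{array}{c|c|c|c}
(m,l)&\mbox{multiplicity}&j_{m,l}^2>&\mbox{contribution}<\\ \hline
(0,1)&1&5.783&0.47153\\
(1,1)&2&14.681&0.29660\\
(2,1)&2&26.37&0.06490\\
(0,2)&1&30.47&0.01905\\
(3,1)&2&40.70&0.01008\\
(1,2)&2&49.21&0.00334\\
(4,1)&2&57.58&0.00113\\
(2,2),\ (0,3),\ (5,1)&2,\ 1,\ 2&70.8,\ 74.8,\ 76.9&0.00036
\end{array}$$
The sum of the last column is $0.86699$. The remaining eigenvalues contribute at most
$$e^{-0.12\cdot95}\,Z_B(0.01)\le25\,e^{-11.4}<0.0003.\eqno\qedhere$$
\end{proof}

We now recall some facts on Hill's equation. Let $p$ be a smooth positive function on $\T$, and consider
\be\label{hill}
-h''-h=\mu\,p\,h\qquad\mbox{on }\R.
\ee
The Liouville substitution $dy=\sqrt p\,d\theta$, $\tilde h=p^{1/4}h$ turns \eqref{hill} into the eigenvalue equation of an operator $H=-d^2/dy^2+V$, with $V$ smooth and periodic of some period $L$. Let $(\mu_j)_{j\ge1}$ be the eigenvalues of \eqref{hill} with the condition $h(\theta+2\pi)=h(\theta)$, and $(\eta_j)_{j\ge1}$ those with the condition $h(\theta+2\pi)=-h(\theta)$. For the following properties we refer to \cite{eas73,jomo82,maos75}.

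\begin{itemize}
\item[(H1)] We have $\mu_1<\eta_1\le\eta_2<\mu_2\le\mu_3<\eta_3\le\eta_4<\cdots$. The spectrum of $H$ on the line is the union of the bands
$$[\mu_1,\eta_1],\quad[\eta_2,\mu_2],\quad[\mu_3,\eta_3],\quad\dots$$
The eigenfunctions of $\mu_{2m}$ and $\mu_{2m+1}$ have exactly $2m$ zeros in $[0,2\pi)$. Those of $\eta_{2m-1}$ and $\eta_{2m}$ have exactly $2m-1$ zeros.

\item[(H2)] Let $n$ be the integrated density of states of $H$ per period. It is a continuous nondecreasing function, which vanishes on $(-\infty,\mu_1]$, is constant on the gaps, and increases from $j-1$ to $j$ on the $j$-th band. The kernel $K$ of $e^{-H}$ is positive, and
$$\int_0^LK(y,y)\,dy=\int_\R e^{-\mu}\,dn(\mu).$$

\item[(H3)] There is a function $\kappa$, the {\it quasi-momentum}, holomorphic in the upper half-plane and continuous up to the real axis, such that
$$\re\kappa\ge0,\qquad\im\kappa\ge0,\qquad|\kappa(\mu)|\le C(1+|\mu|)^{1/2}.$$
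On the real axis $\re\kappa=n$, and on the bands $\im\kappa=0$.
\end{itemize}

The heat kernel of the periodic problem is $\sum_{m\in\mathbb Z}K(y,y'+mL)$. Keeping only the term $m=0$ in its trace, we get from (H2) that
\be\label{pertrace}
\sum_{j\ge1}e^{-\mu_j}\ge\int_\R e^{-\mu}\,dn(\mu).
\ee

\section{Reduction to a problem on the circle}\label{sred}

\subsection{A double eigenvalue}

\begin{lemma}\label{cut}
Let $\Om\subset\R^2$ be a bounded connected open set and let $\lb=\lb_3(\Om)$. There is an open set $\Om'\subset\Om$ such that $\lb_2(\Om')=\lb_3(\Om')=\lb$.
\end{lemma}

\begin{proof}
We may suppose that $\lb_2(\Om)<\lb$. Let $u$ be a real eigenfunction for $\lb$ and let $N=\{x\in\Om:u(x)=0\}$. The points of $N$ where $\nabla u=0$ are isolated, and the rest of $N$ is a countable union of analytic curves. A line meets such a curve in a countable set unless it contains the curve. After a rotation, we may therefore suppose that every vertical line meets $N$ in a countable set. Define the open sets
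$$\Om_s=\Om\setminus\{x\in N\ :\ x_1\le s\},\qquad s\in\R.$$
The function $u$ belongs to $H^1_0(\Om_s)$, so $\lb$ is an eigenvalue of $\Om_s$ for every $s$.

The nondecreasing functions $s\mapsto\lb_j(\Om_s)$ are continuous. Indeed, if $s_i\downarrow s$, the sets $\Om_{s_i}$ increase to $\Om_s$, and the eigenvalues converge by the min-max formula. If $s_i\uparrow s$, a function belonging to all the spaces $H^1_0(\Om_{s_i})$ vanishes quasi-everywhere on $N\cap\{x_1<s\}$. Since $N\cap\{x_1=s\}$ has zero capacity, we get
$$\bigcap_iH^1_0(\Om_{s_i})=H^1_0(\Om_s),$$
and the eigenvalues converge by the compactness of the embedding of $H^1_0(\Om)$ in $L^2(\Om)$.

For $s$ sufficiently negative we have $\Om_s=\Om$. For $s$ large we have $\Om_s=\Om\setminus N$, and the first eigenvalue of this set is $\lb$, because $u$ has constant sign on each of its components. So there is a least $s_0$ such that $\lb_2(\Om_{s_0})=\lb$. For $s<s_0$, the number $\lb$ is an eigenvalue of $\Om_s$ larger than the second one, hence $\lb_3(\Om_s)\le\lb$. By continuity $\lb_3(\Om_{s_0})\le\lb$, and we take $\Om'=\Om_{s_0}$.
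\end{proof}

\subsection{The phase of a complex eigenfunction}

Let $G\subset\R^2$ be a bounded connected open set and let $\lb$ be a multiple eigenvalue of $G$. We choose two linearly independent real eigenfunctions $u,v$ for $\lb$, with $\int_G(u^2+v^2)\,dx=1$, and we write
$$U=u+iv=\rho\,e^{i\varphi}.$$
The phase $\varphi\in\T$ is defined on the open set $\{U\ne0\}$, which has full measure in $G$ by analyticity. We denote by $\nu$ the image of the measure $\rho^2dx$ under $\varphi$; it is a probability measure on $\T$. We also set
$$J=\frac1{2\pi}\int_G\rho^2|\nabla\varphi|^2\,dx,$$
which is finite because $\rho|\nabla\varphi|\le|\nabla U|$.

\begin{prop}\label{phase}
The number $J$ is positive and the support of $\nu$ is the whole of $\T$. For every real $h\in H^1(\T)$, the function $f_h=\rho\,h(\varphi)$ belongs to $H^1_0(G)$ and satisfies
\be\label{energy}
\int_Gf_h^2\,dx=\int_\T h^2\,d\nu,\qquad
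\int_G\big(|\nabla f_h|^2-\lb f_h^2\big)\,dx=J\int_\T\big(h'^2-h^2\big)\,d\theta.
\ee
\end{prop}

\begin{proof}
If $J=0$, then $\varphi$ is constant on some disk. A nontrivial linear combination of $u$ and $v$ then vanishes on that disk, hence on $G$, which is impossible.

Let $g$ be a smooth real function on $\T$. The function $\overline U\,g(\varphi)$ is the composition of $U$ with a Lipschitz map vanishing at the origin, so it is an admissible test function in the equation $-\Delta U=\lb U$. We have
$$\nabla U=e^{i\varphi}\big(\nabla\rho+i\rho\nabla\varphi\big),\qquad
\nabla\big(\overline Ug(\varphi)\big)=e^{-i\varphi}\big(\nabla(\rho g(\varphi))-i\rho g(\varphi)\nabla\varphi\big).$$
The imaginary and the real part of the weak formulation read
\be\label{impart}
\int_G\rho^2|\nabla\varphi|^2g'(\varphi)\,dx=0,
\ee
\be\label{repart}
\int_G\Big(\nabla\rho\cdot\nabla\big(\rho g(\varphi)\big)+\rho^2|\nabla\varphi|^2g(\varphi)\Big)dx=\lb\int_G\rho^2g(\varphi)\,dx.
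\ee
By \eqref{impart}, the image of the measure $\rho^2|\nabla\varphi|^2dx$ under $\varphi$ has zero derivative on $\T$. It is therefore equal to $J\,d\theta$. In particular, the preimage under $\varphi$ of every nonempty open arc has positive area, and so $\nu$ has full support.

Let now $h$ be smooth. Then $f_h\in H^1_0(G)$, again by composition, and
$$|\nabla f_h|^2=\nabla\rho\cdot\nabla\big(\rho\,h(\varphi)^2\big)+\rho^2|\nabla\varphi|^2h'(\varphi)^2.$$
Taking $g=h^2$ in \eqref{repart}, we obtain
$$\int_G\big(|\nabla f_h|^2-\lb f_h^2\big)\,dx=\int_G\rho^2|\nabla\varphi|^2\big(h'(\varphi)^2-h(\varphi)^2\big)\,dx=J\int_\T\big(h'^2-h^2\big)\,d\theta.$$
The first identity in \eqref{energy} is the definition of $\nu$. The two identities show that $h\mapsto f_h$ is bounded from $H^1(\T)$ to $H^1_0(G)$, and the general case follows by density.
\end{proof}

\section{An alternative for the problem on the circle}\label{scircle}

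Throughout this section $J$ is a positive number and $\nu$ is a probability measure on $\T$ with full support. We set
$$q(h)=J\int_\T\big(h'^2-h^2\big)\,d\theta,\qquad
\mu_j=\inf_{\substack{E\subset H^1(\T)\\ \dim E=j}}\ \max_{h\in E\setminus\{0\}}\frac{q(h)}{\int_\T h^2\,d\nu}.$$
Our aim is the following result, whose constants depend neither on $J$ nor on $\nu$.

\begin{teo}\label{alt}
At least one of the following assertions holds:
\begin{enumerate}[(i)]
\item there are nonzero functions $h_1,h_2,h_3\in H^1(\T)$ such that $h_ih_j=0$ for $i\ne j$ and
$$q(h_i)\le0.69\int_\T h_i^2\,d\nu,\qquad i=1,2,3;$$
\item we have $\displaystyle\sum_{j\ge1}e^{-\mu_j}\ge4.137$.
\end{enumerate}
\end{teo}

We prove it by comparing the heat trace with a quadrature formula whose nodes are
$$\alpha=0.59,\qquad\beta=\alpha+0.69=1.28.$$
The sign of the error is given by the next lemma, in which
$$\Psi(s)=2\int_0^1e^{-s(1-y^2)}\,dy,\qquad
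r(s)=\frac{s+\frac12-\alpha-\beta}{(s-\alpha)(s-\beta)}=\frac{s-1.37}{s^2-1.87s+0.7552}.$$

\begin{lemma}\label{kernel}
We have $\Psi(s)>r(s)$ for every $s\in\R\setminus[\alpha,\beta]$.
\end{lemma}

\begin{proof}
For $s<\alpha$ we have $r(s)<0<\Psi(s)$. Let $s>\beta$ and put $Q(s)=(s-\alpha)(s-\beta)$. Then
\be\label{rprime}
Q(s)^2\,r'(s)=-s^2+2.74s-1.8067.
\ee
Since $\sqrt s\,e^s\Psi(s)=2\int_0^{\sqrt s}e^{y^2}dy$, the function $F(s)=\sqrt s\,e^s\big(\Psi(s)-r(s)\big)$ satisfies
$$F'(s)=\sqrt s\,e^s\Big(\frac1s-r'(s)-\Big(1+\frac1{2s}\Big)r(s)\Big)=\frac{e^s}{\sqrt s\,Q(s)^2}\,P(s),$$
where
$$P(s)=0.5702\,s^2-1.641674\,s+1.08763904.$$
One checks that $P(1.28)<0$, $P(1.84)<0$ and $P(1.85)>0$. Hence $F$ attains its minimum on $(\beta,\infty)$ at a point $s_0\in(1.84,1.85)$.

The function $\Psi$ is decreasing, and by \eqref{rprime} so is $r$ on $[1.7,\infty)$. The exponential lies above its Taylor polynomials of odd degree, so that
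$$\Psi(s_0)>\Psi(1.85)\ge2\sum_{m=0}^7\frac{(-3.7)^m}{(2m+1)!!}>0.685.$$
On the other hand, $r(s_0)<r(1.84)=47/70<0.672$. Thus $F(s_0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alt}]
{\it Step 1. The second gap is closed.} In Steps 1--3 we suppose that $d\nu=Jp\,d\theta$, with $p$ smooth and positive. The numbers $\mu_j$ are then the periodic eigenvalues of \eqref{hill}. The functions $\cos\theta$ and $\sin\theta$ solve \eqref{hill} with $\mu=0$ and have two zeros in a period. By (H1) and (H2) we get
$$\mu_2=\mu_3=0,\qquad n(0)=2,$$
and the interval $[\eta_2,\eta_3]$, which contains $0$ in its interior, is included in the spectrum of $H$.

An antiperiodic eigenfunction $h$ for $\eta_3$ has three zeros, which divide $\T$ into three arcs $I_i$. The functions $h_i=|h|1_{I_i}$ satisfy $q(h_i)=\eta_3\int h_i^2\,d\nu$. So (i) holds if $\eta_3\le0.69$.

We suppose from now on that $\eta_3>0.69$, and we prove (ii). Under this assumption
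\be\label{band}
\im\kappa=0\ \mbox{ in a real neighborhood of }[0,0.69],\qquad n(0.69)\le3.
\ee

\smallskip
{\it Step 2. An auxiliary Herglotz function.} For $\im w\ge0$ we define
$$R(w)=\sqrt w\,\kappa(w-\alpha),$$
with the principal branch of the square root. Both factors take values in the closed first quadrant, hence $\im R\ge0$. Since $R$ is continuous up to the real axis, its Nevanlinna representation is
\be\label{nevan}
R(w)=a+bw+\int_\R\Big(\frac1{s-w}-\frac s{1+s^2}\Big)\,d\sigma(s),\qquad d\sigma(s)=\frac1\pi\im R(s)\,ds,
\ee
with $a,b\in\R$ and $\int(1+s^2)^{-1}d\sigma<\infty$. On the real axis
$$\im R(s)=\begin{cases}\sqrt s\,\im\kappa(s-\alpha)&\mbox{if }s\ge0,\\ \sqrt{|s|}\,n(s-\alpha)&\mbox{if }s<0.\end{cases}$$
Fix $w_0<\min\{0,\mu_1+\alpha\}-1$. The positive measure $\sigma$ vanishes on $(-\infty,w_0+1]$ and, by \eqref{band}, in a neighborhood of $[\alpha,\beta]$. In particular \eqref{nevan} holds also at the two nodes, where
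\be\label{nodes}
R(\alpha)=2\sqrt\alpha,\qquad R(\beta)\le3\sqrt\beta.
\ee

\smallskip
{\it Step 3. The quadrature.} Let $\Gamma$ be the path formed by the segment from $w_0$ to $w_0+i$ and the horizontal half-line from $w_0+i$ to $+\infty+i$. We consider the real-linear functionals
$$\LL(F)=\re\int_\Gamma F(w)\,\frac{e^{-w}}{\sqrt w}\,dw,\qquad
\QQ(F)=\frac{\sqrt\pi}{\beta-\alpha}\Big(\big(\beta-\tfrac12\big)F(\alpha)-\big(\alpha-\tfrac12\big)F(\beta)\Big).$$
We evaluate $\LL$ by moving $\Gamma$ to the half-line $[w_0,+\infty)$. For $F=R$, this gives
\be\label{LR}
\LL(R)=\int_{w_0}^{\infty}n(w-\alpha)\,e^{-w}\,dw=e^{-\alpha}\int_\R e^{-\mu}\,dn(\mu).
\ee
If $F$ is real on the real axis, the interval $(w_0,0)$ gives a purely imaginary contribution. Therefore
$$\LL(1)=\sqrt\pi=\QQ(1),\qquad\LL(w)=\frac{\sqrt\pi}2=\QQ(w).$$
For $F(w)=1/(s-w)$ with $s>0$, the half residue at $w=s$ is purely imaginary too. The classical formula for the Hilbert transform of the Gaussian then yields
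$$\LL\Big(\frac1{s-w}\Big)={\rm p.v.}\int_\R\frac{e^{-z^2}}{s-z^2}\,dz
=\frac{2\sqrt\pi}{\sqrt s}\,e^{-s}\int_0^{\sqrt s}e^{y^2}\,dy=\sqrt\pi\,\Psi(s).$$
The first and the last member are real-analytic functions of $s\in(w_0,+\infty)$, so they agree on this whole interval. A direct computation gives
$$\QQ\Big(\frac1{s-w}\Big)=\sqrt\pi\,r(s).$$

We now apply $\LL-\QQ$ to \eqref{nevan}. Fubini's theorem can be used, because for $w\in\Gamma$ and $s\ge w_0+1$ the integrand in \eqref{nevan} is bounded by $C(1+|w|)^3/(1+s^2)$. By Lemma \ref{kernel},
$$\LL(R)-\QQ(R)=\sqrt\pi\int_\R\big(\Psi(s)-r(s)\big)\,d\sigma(s)\ge0.$$
Combining this with \eqref{pertrace}, \eqref{LR} and \eqref{nodes}, and using $\alpha>1/2$, we conclude that
$$\sum_{j\ge1}e^{-\mu_j}\ge e^\alpha\,\QQ(R)\ge\frac{e^{0.59}\sqrt\pi}{0.69}\Big(1.56\sqrt{0.59}-0.27\sqrt{1.28}\Big)=4.1372\ldots$$

\smallskip
{\it Step 4. General measures.} There are constants $c,C>0$ such that
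\be\label{coerc}
q(h)+C\int_\T h^2\,d\nu\ge c\,\|h\|_{H^1}^2\qquad\mbox{for every }h\in H^1(\T).
\ee
Otherwise, we could find $h_m$ with $\|h_m\|_{H^1}=1$ and $q(h_m)+m\int h_m^2\,d\nu\le1/m$. A subsequence converges uniformly to a function which vanishes on the support of $\nu$, that is, everywhere. Along this subsequence $q(h_m)\to J>0$, a contradiction.

Let $\nu_\eps$ be probability measures with smooth positive densities, converging weakly to $\nu$ as $\eps\to0$. Since $H^1(\T)$ is compactly embedded in $C(\T)$, we have $\int h^2\,d\nu_\eps\to\int h^2\,d\nu$ uniformly on bounded subsets of $H^1(\T)$. So \eqref{coerc} holds for $\nu_\eps$ when $\eps$ is small, with $c/2$ in place of $c$, and the min-max formula gives $\mu_j(\nu_\eps)\to\mu_j(\nu)$ for every $j$.

If $h$ vanishes at $j-1\ge1$ equally spaced points, then
$$\int_\T h^2\,d\nu_\eps\le\max_\T h^2\le\frac{2\pi}{j-1}\int_\T h'^2\,d\theta.$$
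Thus $\mu_j(\nu_\eps)\ge\frac c{4\pi}(j-1)-C$, uniformly in $\eps$. If (ii) holds for $\nu_\eps$ along a sequence $\eps\to0$, it holds for $\nu$ by dominated convergence.

In the opposite case (i) holds for $\nu_\eps$ along a sequence, with functions $h_i^\eps$ which we normalize by $\int(h_i^\eps)^2\,d\nu_\eps=1$. They are bounded in $H^1(\T)$ by \eqref{coerc}. Up to a subsequence they converge uniformly and weakly in $H^1(\T)$, and their limits satisfy (i) for $\nu$.
\end{proof}

\section{The lower bound for the third eigenvalue}\label{smain}

\begin{teo}\label{main}
For every nonempty open set $\Om\subset\R^2$ of finite area,
$$\lb_3(\Om)\,|\Om|\ge12.01\,\pi.$$
In particular, P\'olya's inequality \eqref{polya} holds strictly for $k=3$.
\end{teo}

\begin{proof}
The set $\Om$ is the union of an increasing sequence of sets $\Om_i$, each of them a finite union of open disks, and $\lb_3(\Om_i)\to\lb_3(\Om)$. Joining the disks by thin tubes adds as little area as we wish and does not increase $\lb_3$. It is thus enough to consider a bounded connected set $\Om$. By scaling we suppose that $|\Om|=\pi$, and we have to show that $\lb:=\lb_3(\Om)\ge12.01$.

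Let $\Om'$ be the set given by Lemma \ref{cut}. Suppose first that no component of $\Om'$ has three eigenvalues less than or equal to $\lb$. Then either three components have $\lb_1\le\lb$, or one component has $\lb_2\le\lb$ and another has $\lb_1\le\lb$. In both cases, the inequalities of Faber--Krahn and Krahn--Szeg\H o give $\lb\ge3j_{0,1}^2>17$.

We may therefore suppose that some component $G$ of $\Om'$ satisfies $\lb_3(G)\le\lb$. Since $\lb_2(G)\ge\lb_2(\Om')=\lb$, the number $\lb$ is a multiple eigenvalue of $G$. Let $J$ and $\nu$ be as in Proposition \ref{phase}, and put $t=0.13$. We apply Theorem \ref{alt} to the number $tJ$ and the measure $\nu$. With this choice, \eqref{energy} becomes
\be\label{scaled}
\frac{\int_G|\nabla f_h|^2\,dx}{\int_Gf_h^2\,dx}=\lb+\frac1t\,\frac{q(h)}{\int_\T h^2\,d\nu}\qquad\mbox{for every }h\in H^1(\T)\setminus\{0\}.
\ee

If (i) holds, the three sets $\{f_{h_i}\ne0\}$ are pairwise disjoint subsets of $G$, and one of them has area at most $\pi/3$. By \eqref{fk} and \eqref{scaled},
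$$\lb\ge3j_{0,1}^2-\frac{0.69}{0.13}>17.349-5.308>12.04.$$

If (ii) holds, we use the functions $f_h$ in the min-max formula for the eigenvalues of $G$. The linear map $h\mapsto f_h$ is injective, so \eqref{scaled} gives
$$\lb_j(G)\le\lb+\frac{\mu_j}t\qquad\mbox{for every }j\ge1.$$
By Theorem \ref{lutt} and Lemma \ref{disk},
$$4.137\,e^{-t\lb}\le\sum_{j\ge1}e^{-t\lb-\mu_j}\le Z_G(t)\le Z_B(t)<0.8673.$$
Consequently
$$\lb>\frac1{0.13}\log\frac{4.137}{0.8673}=12.018\ldots,$$
which concludes the proof.
\end{proof}

\begin{oss}
A quasi-open set is contained in open sets of arbitrarily close measure. Theorem \ref{main} therefore holds for quasi-open sets as well, and in particular for the minimizers of $\lb_3$ found in \cite{buhe00}. Comparing with the disk, we obtain
$$37.73<\lb_3^*<46.13,$$
while $\lb_2^*<36.34$ and P\'olya's value is $12\pi<37.70$.
\end{oss}

\section{Open problems and complements}\label{scomm}

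We end with two comments on the scope of the method and with the questions that it leaves open.

\begin{enumerate}
\item The constant in assertion (ii) of Theorem \ref{alt} is nearly optimal. Let $\nu$ be the uniform measure and put $b=2\pi J$. The numbers $\mu_j$ are $b(m^2-1)$ with $m\in\mathbb Z$, and (i) fails as soon as $\frac54b>0.69$. For $b$ slightly larger than $0.552$, the sum in (ii) is smaller than $4.144$.

\item The functions $\rho\,h(\varphi)$ do not oscillate along the level curves of $\varphi$, so our lower bound for the heat trace ignores all the transversal modes. Taking them into account seems the natural way to increase the constant $12.01$.

\item Does \eqref{polya} hold for $k=4$ on every planar open set? The proof of Lemma \ref{cut} produces a multiple eigenvalue at any index, and Proposition \ref{phase} applies to it. However, we have not been able to deduce the bound $\lb_4^*\ge16\pi$ in this way.

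\item Is it true that $\lb_3^*=\pi j_{1,1}^2$? This conjecture of Wolf and Keller remains open.
\end{enumerate}

\end{document}
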